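# The EM algorithm achieves the minimax rate for univariate Gaussian mixtures with any number of components in polynomially many iterations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We analyze the EM algorithm for Gaussian location mixtures on the line, with both weights and means updated and the means confined to bounded intervals. We assume no separation between components and no lower bound on their weights.

For every $k$, and from every start with positive weights and distinct means, EM with $k$ components estimates a $k$-component mixture at the minimax rates: $n^{-1/2}$ in Hellinger distance and $n^{-1/(4k-2)}$ in Wasserstein distance. The number of iterations is polynomial in $n$, with an exponent that does not depend on $k$. This answers a question of Wu and Zhou, who treated two symmetric components.

The guarantee extends to the nonparametric problem. With $k\ge\log n/\log\log n$ components, EM estimates *every* Gaussian mixture with compactly supported mixing distribution to Hellinger error $O(\log n/\sqrt n)$ in $\mathrm{poly}(n,k)$ iterations. The proof combines a Harnack inequality for the likelihood geometry, obtained from the Harish-Chandra–Itzykson–Zuber integral, with a potential that increases whenever the likelihood stalls.

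## 1 Introduction

The EM algorithm [DLR77] is the standard way to fit a mixture model. It never decreases the likelihood, but this says little about the estimate it produces. Mixture likelihoods have many critical points, and they become very flat when components overlap. One wants to know whether EM reaches the best possible statistical accuracy, from which starting points, and after how many iterations.

Wu and Zhou [WZ21] answered these questions for two symmetric components, without any separation condition. They left general mixtures open. In particular, they asked whether EM on the line can match the optimal and adaptive rates of Heinrich and Kahn [HK18], which the method of moments attains [WY20]. They pointed to the bad fixed points of [JZB+16] as an obstacle. We show that it can, for every number of components.

### 1.1 Gaussian mixture model

Let $\mathcal M_R$ be the set of probability measures on $[-R,R]$, where $R\ge1$, and let $\mathcal M_{R,k}$ consist of those with at most $k$ atoms. Write $P_\mu=\mu*N(0,1)$. We observe iid $Y_1,\dots,Y_n\sim P_{\mu_*}$ with $\mu_*\in\mathcal M_R$. Let $\varphi$ be the standard normal density, let $\mathbb E_n$ denote the sample average, and put
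$$
e_\theta(y)=e^{\theta y-\theta^2/2},\qquad f_\mu=\int e_\theta\,d\mu(\theta),\qquad \ell_n(\mu)=\mathbb E_n\log f_\mu(Y).
$$
Then $P_\mu$ has density $f_\mu\varphi$, and $\ell_n$ is the average log-likelihood up to an additive constant. Define
$$
D_\mu(\theta)=\mathbb E_n\frac{e_\theta(Y)}{f_\mu(Y)},\qquad 
T_\mu(\theta)=\frac{\mathbb E_n[Ye_\theta(Y)/f_\mu(Y)]}{D_\mu(\theta)}=\theta+\frac{D_\mu'(\theta)}{D_\mu(\theta)}. \tag{1}
$$

We fit $\mu=\sum_{j=1}^kw_j\delta_{\theta_j}$ with $k\ge2$. A *start* is any choice, possibly depending on the data, of positive weights $w_j^0$ summing to one and means $-R\le\theta_1^0<\dots<\theta_k^0\le R$. As in the minimax theory, the parameter space is compact: the $j$th mean ranges over
$$
I_j=[\theta_j^0-2R-1,\ \theta_j^0+2R+1]\supset[-R-1,R+1].
$$
Let $\mathrm{clip}_j$ map a point to the nearest point of $I_j$. The exact EM iteration for this parameter space is
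$$
w_j^{t+1}=w_j^t\,D_{\mu_t}(\theta_j^t),\qquad \theta_j^{t+1}=\mathrm{clip}_j\big(T_{\mu_t}(\theta_j^t)\big). \tag{2}
$$
It agrees with the unconstrained iteration unless a mean reaches the end of its interval. We use translated intervals, rather than a common one, so that two means are never clipped to the same point. Means that coincide can never separate again.

The start enters our bounds only through
$$
K_0=1+\log\frac1\alpha,\qquad \alpha=\min\Big\{\min_jw_j^0,\ \min_{j<k}(\theta_{j+1}^0-\theta_j^0)\Big\}.
$$
With equal weights, equally spaced means give $K_0=O(\log k)$. Independent uniform means give $K_0=O(\log(kn))$ with probability at least $1-1/n$.

### 1.2 Main results

Let $H^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$, let $W_1$ be the Wasserstein distance, and let $M_j(\mu)$ be the $j$th moment of $\mu$. Constants $c,C$ depend only on $R$, and $c_k,C_k$ depend only on $R$ and $k$. The exponent $A$ is an absolute constant. Our proof, which is not optimized, gives $A=121$.

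**Theorem 1 (Finite mixtures).** *Let $\mu_*\in\mathcal M_{R,k}$. There is a random variable $\Delta_n$ with $\mathbb E\Delta_n\le C_k/\sqrt n$ such that, for every start and every $t\ge1$,*
$$
H(P_{\mu_t},P_{\mu_*})+\max_{j\le2k-1}|M_j(\mu_t)-M_j(\mu_*)|\le\Delta_n+C_kK_0\,t^{-1/A}. \tag{3}
$$

The bound is uniform over $\mathcal M_{R,k}$, so the true centers may be arbitrarily close and the true weights arbitrarily small.

**Corollary 1.** *Let $\sup$ range over all starts and all $t\ge(K_0\sqrt n)^A$. For every $\mu_*\in\mathcal M_{R,k}$,*
$$
\mathbb E\sup H(P_{\mu_t},P_{\mu_*})\le C_kn^{-1/2},\qquad \mathbb E\sup W_1(\mu_t,\mu_*)\le C_kn^{-1/(4k-2)}.
$$
*Moreover, every $\mu_\circ\in\mathcal M_{R,k}$ with exactly $k_\circ$ atoms has a $W_1$-neighborhood in $\mathcal M_{R,k}$ such that, uniformly over $\mu_*$ in it,*
$$
\mathbb E\sup W_1(\mu_t,\mu_*)=O\big(n^{-1/(4(k-k_\circ)+2)}\big).
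$$

These are the minimax and local minimax rates [HK18, WY20], with no logarithmic loss. Our second result allows any number of fitted components and any mixing distribution.

**Theorem 2 (Arbitrary mixing distributions).** *Let $\mu_*\in\mathcal M_R$. With probability at least $1-C/n$, simultaneously for all $k\ge2$, all starts and all $t\ge1$,*
$$
H(P_{\mu_t},P_{\mu_*})\le\frac{C\log n}{\sqrt n}+\Big(\frac Ck\Big)^k+CkK_0\,t^{-1/A}. \tag{4}
$$
*The likelihood gap $\sup_{\nu\in\mathcal M_{3R+1}}\ell_n(\nu)-\ell_n(\mu_t)$ is at most the square of the right side. If $\mu_*$ has at most $k$ atoms, the right side may be replaced by $C^k(n^{-1/2}\log n+kK_0t^{-1/A})$.*

The three terms of (4) are the statistical, approximation and optimization errors. For $k\ge\log n/\log\log n$ and $t\ge(kK_0\sqrt n)^A$, the squared Hellinger error is $O(\log^2n/n)$. This equals the classical bound for the nonparametric MLE [Zha09]. It is within logarithmic factors of the minimax rate $\log n/(n\log\log n)$ [PW21, CW26]. For $k$-component mixtures, the two bounds of Theorem 2 together give $H\le n^{-1/2+o(1)}$ uniformly in $k$.

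**Remark (Why EM does not get stuck).** Suppose that the likelihood has almost stopped increasing while the fit is still poor. We show that the fitted mass then sits near $l<k$ points $c_1,\dots,c_l$, and that
$$
D_\mu(x)-1\approx g(x)\prod_{a\le l}(x-c_a)^2\qquad\text{with }g>0 .
$$
By (2), a component far from every $c_a$ gains weight, and two components near the same $c_a$ move apart. Either effect increases a potential built from the logarithms of the weights and of the gaps between means. The first effect requires the weights to be updated. In the counterexamples of [JZB+16] they are held fixed.

### 1.3 Related work

For two symmetric components, local convergence of EM was proved in [BWY17] and global convergence of the population iteration in [XHM16, DTZ17]. Finite-sample optimality without separation is due to [WZ21] and, for unequal weights, [WB22]. The case where the truth is a single Gaussian is studied in [DHK+20, XFD24]. Xu, Hsu and Maleki [XHM18] found that learning the weights removes spurious maxima in a two-component model.

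For $k\ge3$, Jin et al. [JZB+16] showed that the likelihood with fixed equal weights has bad local maxima, already on the line. Local convergence is known for well-separated mixtures [KC20, SN21, BKL25]. The closest global result is that of Zhou, Xu, Fazel and Du [ZXFD25]. It treats an over-parameterized gradient EM that re-optimizes the weights at each step. It holds in any dimension but requires well-separated components, a requirement examined further in [ZZX+26]. Our results are one-dimensional, and they require neither separation nor over-parameterization.

The use of EM for the nonparametric MLE goes back to Laird [Lai78]. When the atoms are frozen on a grid, the problem is convex and EM converges [CT84]. For moving atoms, Yan, Wang and Rigollet [YWR24] analyze a related Wasserstein–Fisher–Rao scheme in the limit of infinitely many particles; see also [WJL+26]. We know of no earlier polynomial bound for EM with finitely many moving atoms and an arbitrary mixing distribution.

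Several ingredients of the proof are classical. The function $D_\mu$ and the use of total positivity to count its zeros come from [Kar68, Lin83, LR93]. Hermite interpolation is central to [WY20]. The matrix integral is from [HC57, IZ80], and our choice of interpolation nodes is a weighted Fekete construction.

Counting zeros does not by itself bound the running time, because unperturbed gradient methods can take exponential time to pass saddle points [DJL+17]. Nor does it say how much sampling noise can be tolerated. The potential of Section 3 deals with the first issue. The second is handled by a quantitative form of total positivity whose constant does not depend on the number of nodes.

### 1.4 Notations

Put $L=3R+1$, so that every iterate lies in $\mathcal M_{L,k}$. For $\mu\in\mathcal M_L$,
$$
e^{-L|y|-L^2/2}\le f_\mu(y)\le e^{L|y|},\qquad |f_\mu'(y)/f_\mu(y)|\le L. \tag{5}
$$
A *node tuple* is a point $z=(z_1,\dots,z_N)\in[-L,L]^N$, with repetitions allowed. Write $Q_z(x)=\prod_i(x-z_i)$, and let $G[z_1,\dots,z_i]$ denote divided differences. Newton's formula reads $G(x)=h(x)+Q_z(x)G[z,x]$, where $h$ is the Hermite interpolant of $G$ at $z$.

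A divided difference on $i$ nodes is an average of $G^{(i-1)}/(i-1)!$ over their convex hull. So for entire $G$ and $s>0$, Cauchy's estimate gives
$$
|G[z_1,\dots,z_i]|\le s^{1-i}\sup_{\theta\in\mathbb C,\ |\theta|\le L+s}|G(\theta)|. \tag{6}
$$
The function $e[z_1,\dots,z_i]$ of $y$ is the divided difference of $\theta\mapsto e_\theta(y)$.

### 1.5 Organization

Section 2 develops the geometry of the likelihood. Section 3 gives a deterministic convergence theorem. Section 4 verifies its assumptions and proves the main results. Section 5 discusses open problems. The lemmas of Sections 2–4 are proved in Sections 6–8.

## 2 Geometry of the likelihood: a Harnack inequality

For $\mu\in\mathcal M_L$ define
$$
\langle u,v\rangle_\mu=\int\frac{uv}{f_\mu}\,\varphi,\qquad F=f_{\mu_*}-f_\mu,\qquad \chi(\mu)=\|F\|_\mu .
$$
Thus $\chi(\mu)^2$ is the $\chi^2$-divergence of $P_{\mu_*}$ from $P_\mu$, and it dominates $H^2$. We write $\|\cdot\|_0$ for the norm of $L^2(\varphi)$.

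The *residual* $r=D_\mu-1$ satisfies $r(\theta)=\mathcal R(e_\theta)$, where
$$
\mathcal R(u)=\mathbb E_n\frac u{f_\mu}-\int u\varphi=\langle u,F\rangle_\mu+(\mathbb E_n-\mathbb E)\frac u{f_\mu}. \tag{7}
$$

Let $\mathcal V_z$ be the $N$-dimensional span of $e[z_1,\dots,z_i]$, $i\le N$. It contains each $e_{z_i}$. To $u=\sum_ia_ie[z_1,\dots,z_i]$ we attach the functional $\lambda_u(G)=\sum_ia_iG[z_1,\dots,z_i]$. Then $u(y)=\lambda_u(\theta\mapsto e_\theta(y))$ and $\mathcal R(u)=\lambda_u(r)$.

**Lemma 1.** *Let $z$ have $N$ nodes, and let $u\in\mathcal V_z$ and $\mu\in\mathcal M_L$.*

*(a) We have $|a_i|\le(L+\sqrt N)^{i-1}\|u\|_0$. For entire $G$, $|\lambda_u(G)|\le N\|u\|_0\sup_{|\theta|\le2L+\sqrt N}|G(\theta)|$.*

*(b) $|u(y)|\le e^{C(N+\sqrt N|y|)}\|u\|_0$ for all $y\in\mathbb C$.*

*(c) $e^{-CN}\|u\|_0\le\|u\|_\mu\le e^{CN}\|u\|_0$.*

*(d) $\|e[z,x]\|_\mu\le(C/N)^{N/2}$ for $x\in[-L,L]$.*

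The next lemma is the main tool. For node tuples $z,z'$ of the same length $N$, let
$$
\Gamma(z,z')=\det\Big[\big\langle e[z_1,\dots,z_i],\,e[z_1',\dots,z_j']\big\rangle_\mu\Big]_{i,j\le N}.
$$

**Lemma 2 (Harnack inequality).** *For every $N$ and every $\mu\in\mathcal M_L$, the determinant $\Gamma(z,z')$ is positive. Each of the $2N$ first partial derivatives of $\log\Gamma$ is at most $2L$ in absolute value.*

Let $\Pi_z$ be the orthogonal projection onto $\mathcal V_z$ for $\langle\cdot,\cdot\rangle_\mu$, and put $b_x=(I-\Pi_z)e[z,x]$. By Newton's formula,
$$
(I-\Pi_z)F=\int Q_z(x)\,b_x\,d(\mu_*-\mu)(x). \tag{8}
$$

**Lemma 3.** *Let $\beta=\sup_{|x|\le L}\|b_x\|_\mu$.*

*(a) $\langle b_x,b_{x'}\rangle_\mu\ge e^{-8L^2}\beta^2$ for all $x,x'\in[-L,L]$.*

*(b) If $z'$ also has $N$ nodes, then $\|\Pi_zu\|_\mu\ge e^{-4L^2N}\|u\|_\mu$ for all $u\in\mathcal V_{z'}$.*

Part (a) is used as follows. If $z$ lists each atom of $\mu$ twice, then $Q_z$ is nonnegative and vanishes on the support of $\mu$. So (8) is a positive combination of vectors that all lie in a fixed acute cone. Every $b_x$ therefore detects a constant fraction of the unexplained error, however many atoms there are.

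## 3 Deterministic analysis of the EM iteration

In this section the data are fixed. Let $\delta>0$ be a small target accuracy, and set
$$
m=\Big\lceil\frac{3\log(1/\delta)}{\log\log(1/\delta)}\Big\rceil,\qquad\text{so that}\qquad m^m=\delta^{-3+o(1)},\quad C^m=\delta^{-o(1)}\quad(\delta\to0).
$$
We use two conditions.

**(C1)** $\mathbb E_ne^{(2L+1)|Y|}\le C_0$, and each of the intervals $[1,2]$ and $[-2,-1]$ contains at least $n/C_0$ observations.

**(C2)** For all $\mu\in\mathcal M_{L,k}$, all $z$ with at most $2\min(k,m)+1$ nodes, and all $u\in\mathcal V_z$,
$$
\Big|(\mathbb E_n-\mathbb E)\frac u{f_\mu}\Big|\le\big(\delta+\sqrt\delta\,\chi(\mu)\big)\|u\|_\mu .
$$

We fix $C_0=C_0(R)$ so large that, by Chebyshev's inequality, (C1) holds with probability at least $1-C/n$.

**Theorem 3.** *There are $C_1$ and $\delta_0>0$, depending only on $R$, with the following property. Assume (C1) and (C2) with $\delta\le\delta_0$. Let $\varepsilon=C_1\delta+(C_1/k)^k$. If $\mu_*\in\mathcal M_{R,k}$, one may instead take $\varepsilon=C_1^k\delta$. Then, from every start, $\chi(\mu_t)\le\varepsilon$ for some $t\le(kK_0/\delta)^{121}$.*

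Throughout the proof, $C_1$ is chosen large and then $\delta_0$ is chosen small. We set
$$
\Lambda=\frac{kK_0}\delta,\qquad \kappa=\Lambda^{-3},\qquad B=\Lambda^{25},\qquad \rho=\Lambda^{-33},\qquad \gamma=\Lambda^{-43}. \tag{9}
$$
A superscript $+$ marks the result of one EM step.

### 3.1 Properties of the EM map

**Lemma 4.** *Assume (C1).*

*(a) For $\mu\in\mathcal M_L$, we have $|\ell_n(\mu)|\le C$. On $[-L,L]$, we have $c\le D_\mu\le C$ and $T_\mu'\ge c$, and the first three derivatives of $D_\mu$ are bounded by $C$.*

*(b) $\ell_n(\mu^+)-\ell_n(\mu)\ge\frac12\|w^+-w\|_1^2+\frac12\sum_jw_j^+(\theta_j^+-\theta_j)^2$.*

*(c) $\theta_{j+1}^+-\theta_j^+\ge\min\{c(\theta_{j+1}-\theta_j),\alpha\}$. In particular, the means remain distinct and ordered.*

Call a step *slow* if $\ell_n(\mu^+)-\ell_n(\mu)\le\gamma^2$. The next lemma describes every slow step at which the fit is poor.

**Lemma 5.** *In the setting of Theorem 3, suppose that the step from $\mu$ is slow and that $\chi(\mu)>\varepsilon$. Then there are $l<\min(k,m)$ fitted means $c_1,\dots,c_l\in[-R,R]$ such that $q(x)=\prod_a(x-c_a)$ satisfies $|q'(c_a)|\ge\sqrt\kappa$ for each $a$. Moreover, there are smooth functions $h,g$ such that, on $[-L,L]$,*
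$$
D_\mu-1=h+q^2g,\qquad \max(|h|,|h'|,|h''|)\le\rho,\qquad g\ge\delta^3. \tag{10}
$$

### 3.2 A potential that increases when the likelihood stalls

Define
$$
\Psi=B\sum_{j=1}^k\log w_j+\sum_{j=1}^{k-1}\log(\theta_{j+1}-\theta_j).
$$

**Lemma 6.** *In the setting of Theorem 3, every step satisfies $\Psi^+-\Psi\ge-2B\Lambda$. A slow step with $\chi(\mu)>\varepsilon$ satisfies $\Psi^+-\Psi\ge\Lambda^{-7}$.*

*Proof of Theorem 3.* Consider the steps taken before $\chi(\mu_t)$ first falls to $\varepsilon$ or below. The likelihood is nondecreasing and bounded, so at most $C\gamma^{-2}\le\Lambda^{87}$ of these steps are not slow. Together they decrease $\Psi$ by at most $2\Lambda^{113}$.

Initially $\Psi\ge-2B\Lambda$, and at all times $\Psi\le k\log(2L)\le\Lambda$. By Lemma 6, the number of slow steps is therefore at most
$$
\Lambda^7(\Lambda+2\Lambda^{26}+2\Lambda^{113})\le5\Lambda^{120}.
$$
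The total number of steps is at most $\Lambda^{121}$. ∎

## 4 Concentration and proofs of the main results

Theorem 3 produces one good iterate. The two lemmas below verify (C2). They also compare the likelihood with the loss, so that monotonicity of EM carries the guarantee to all later iterates.

For fixed $k$, let $S_n$ be the supremum of $|(\mathbb E_n-\mathbb E)[u/f_\nu]|$ over all $\nu\in\mathcal M_{L,2k}$, all $z$ with at most $2k+1$ nodes, and all $u\in\mathcal V_z$ with $\|u\|_0\le1$.

**Lemma 7.** *We have $\mathbb ES_n\le C_k/\sqrt n$. If $\mu_*\in\mathcal M_{R,k}$, then for all $\mu\in\mathcal M_{L,k}$,*
$$
c_k\|F\|_0^2-S_n\|F\|_0\le\ell_n(\mu_*)-\ell_n(\mu)\le C_k\|F\|_0^2+S_n\|F\|_0. \tag{11}
$$

**Lemma 8.** *Let $\mu_*\in\mathcal M_R$ and $n\ge n_0(R)$. With probability at least $1-C/n$, the following hold for all $\mu\in\mathcal M_L$.*

*(a) If $z$ has at most $4\log n/\log\log n$ nodes and $u\in\mathcal V_z$, then*
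$$
\Big|(\mathbb E_n-\mathbb E)\frac u{f_\mu}\Big|\le\Big(\frac{C\log n}{\sqrt n}+n^{-1/4}\chi(\mu)\Big)\|u\|_\mu .
$$

*(b) $H^2(P_\mu,P_{\mu_*})-\dfrac{C\log^2n}n\le\ell_n(\mu_*)-\ell_n(\mu)\le\chi(\mu)^2+\dfrac{C\log^2n}n$.*

*Proof of Theorem 1.* Fix a start and a time $t$, and put $\delta=C_kS_n+kK_0t^{-1/A}$. By Lemma 1(c), condition (C2) holds.

Suppose that (C1) holds and $\delta\le\delta_0$. Theorem 3 gives a time $\tau\le t$ with $\chi(\mu_\tau)\le C_k\delta$. Since $F$ lies in a space $\mathcal V_z$ with $2k$ nodes, Lemma 1(c) shows that $\chi$ and $\|F\|_0$ are comparable up to factors $C_k$. The upper bound in (11) and monotonicity give
$$
\ell_n(\mu_*)-\ell_n(\mu_t)\le\ell_n(\mu_*)-\ell_n(\mu_\tau)\le C_k\delta^2.
$$
The lower bound in (11) then gives $\|f_{\mu_*}-f_{\mu_t}\|_0\le C_k\delta$. This bounds $H$. It also bounds the moments, because the Hermite expansion of $e_\theta$ gives
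$$
\|f_{\mu_*}-f_{\mu_t}\|_0^2=\sum_j\frac{(M_j(\mu_*)-M_j(\mu_t))^2}{j!}.
$$

The left side of (3) never exceeds $C_k$, which covers the remaining cases. So (3) holds with $\Delta_n=C_k(S_n+\mathbf 1\{\text{(C1) fails}\})$. ∎

*Proof of Corollary 1.* Let $\Delta=\Delta_n+C_k/\sqrt n$, which bounds the left side of (3) for the times considered. By [WY20, Proposition 1], two members of $\mathcal M_{L,k}$ whose first $2k-1$ moments differ by at most $\Delta$ are within $W_1$-distance $C_k\Delta^{1/(2k-1)}$. Jensen's inequality gives the global rates.

By [HK18, Theorem 6.3], there is a $W_1$-ball around $\mu_\circ$ in $\mathcal M_{L,k}$ on which $W_1(\mu,\mu')^{2(k-k_\circ)+1}$ is at most a constant times the Kolmogorov distance between $P_\mu$ and $P_{\mu'}$. The Kolmogorov distance is at most $H$. Let $\mu_*$ lie in the concentric ball of half the radius. If $\mu_t$ lies in the larger ball, then $W_1(\mu_t,\mu_*)=O(\Delta^{1/(2(k-k_\circ)+1)})$. Otherwise the global inequality bounds $\Delta$ away from zero, and the same estimate holds. Apply Jensen's inequality again. ∎

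*Proof of Theorem 2.* We may assume that $n$ is large. Work on the event that (C1) and the conclusions of Lemma 8 hold. Put $\delta=Cn^{-1/2}\log n+kK_0t^{-1/A}$. If $\delta>\delta_0$, the claims follow from $H\le\sqrt2$ and Lemma 4(a).

Otherwise $2m+1\le4\log n/\log\log n$ and $n^{-1/4}\le\sqrt\delta$, so Lemma 8(a) implies (C2). Theorem 3 gives $\tau\le t$ with $\chi(\mu_\tau)\le\varepsilon$, for either admissible value of $\varepsilon$. Lemma 8(b) and monotonicity yield
$$
H^2(P_{\mu_t},P_{\mu_*})-\frac{C\log^2n}n\le\ell_n(\mu_*)-\ell_n(\mu_t)\le\varepsilon^2+\frac{C\log^2n}n .
$$
Lemma 8(b) also gives $\sup_{\nu\in\mathcal M_L}\ell_n(\nu)\le\ell_n(\mu_*)+C\log^2n/n$. All the claims follow. ∎

## 5 Discussions and open problems

**The number of iterations.** A convergence rate faster than polynomial cannot be expected. The population iteration already converges polynomially when two symmetric components are fitted to one Gaussian [DHK+20, WZ21]. Our exponent is surely far from the truth, and finding the optimal one is open. Our constants also grow rapidly with $R$.

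**The constraint on the means.** The intervals $I_j$ are needed to control sampling noise. For $\mu=\mu_*=\delta_0$, the variance of $D_\mu(\theta)$ is $(e^{\theta^2}-1)/n$. A light component that travels far out is therefore driven by noise, which is the phenomenon behind [Har85]. We do not know whether the constraint can be dropped for a fixed start such as an equally spaced one.

**Extensions.** Lemma 2 is specific to one dimension, and we make no claim about multivariate mixtures. Unknown variances also remain open. Theorem 3, on the other hand, uses the data only through (C1) and (C2). It applies to dependent or misspecified data whenever these two conditions can be checked.

## 6 Proofs in Section 2

*Proof of Lemma 1.* Expand $e_\theta=\sum_j\theta^j\mathrm{He}_j/j!$ in Hermite polynomials. Then $\|u\|_0^2=\sum_j\lambda_u(x^j)^2/j!$, so $|\lambda_u(x^j)|\le N^{j/2}\|u\|_0$ for $j\le N$. Since $a_i=\lambda_u\big(\prod_{j<i}(x-z_j)\big)$, expanding the product gives the bound on $a_i$. Combining it with (6) at $s=L+\sqrt N$ proves (a).

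For (b), apply (a) to $G(\theta)=e_\theta(y)$ and use $|e_\theta(y)|\le e^{|\theta||y|+|\theta|^2/2}$.

By (b) and (5), $\int u^2f_\mu^{\pm1}\varphi\le e^{CN}\|u\|_0^2$. The minus sign gives the upper bound in (c). The plus sign gives the lower bound, because $\|u\|_0^2\le\|u\|_\mu(\int u^2f_\mu\varphi)^{1/2}$.

Finally, (6) with $s=\sqrt N$ gives $|e[z,x](y)|\le N^{-N/2}e^{C(N+\sqrt N|y|)}$. Integrating proves (d). ∎

*Proof of Lemma 2.* Put $V=-\log(\varphi/f_\mu)$, so that $V'(y)=y+f_\mu'(y)/f_\mu(y)$. Let $\mathsf v(z)=\prod_{i<j}(z_j-z_i)$.

First let each tuple have distinct entries. The passage from function values to divided differences is triangular, so $\Gamma(z,z')=\det[\langle e_{z_i},e_{z_j'}\rangle_\mu]/(\mathsf v(z)\mathsf v(z'))$. Andréief's identity gives
$$
\Gamma(z,z')=\frac{e^{-(|z|^2+|z'|^2)/2}}{N!}\int_{\mathbb R^N}\frac{\det[e^{z_iy_a}]}{\mathsf v(z)}\,\frac{\det[e^{z_j'y_a}]}{\mathsf v(z')}\prod_ae^{-V(y_a)}\,dy .
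$$
Let $Z=\mathrm{diag}(z)$ and $Z'=\mathrm{diag}(z')$, and let $dU$ be Haar probability measure on the unitary group $U(N)$. The Harish-Chandra–Itzykson–Zuber formula [HC57, IZ80] states that
$$
\int e^{\mathrm{tr}(ZU\,\mathrm{diag}(y)\,U^*)}\,dU=\Big(\prod_{p=1}^{N-1}p!\Big)\frac{\det[e^{z_iy_a}]}{\mathsf v(z)\mathsf v(y)} .
$$
Apply it to both determinants. The resulting factor $\mathsf v(y)^2$ is the Jacobian in Weyl's integration formula for Lebesgue measure $dX$ on Hermitian matrices. Hence
$$
\Gamma(z,z')=c(N)\,e^{-(|z|^2+|z'|^2)/2}\iint\exp\Big(\mathrm{tr}\big[(Z+UZ'U^*)X\big]-\mathrm{tr}\,V(X)\Big)\,dX\,dU, \tag{12}
$$
where $c(N)>0$ depends only on $N$. By (5), the integrand has Gaussian decay in $X$. By continuity, (12) holds for all node tuples. In particular $\Gamma>0$.

Let $\mathbf E$ denote expectation under the probability measure proportional to the integrand. Then $\partial_{z_i}\log\Gamma=-z_i+\mathbf EX_{ii}$. The derivative of $\mathrm{tr}\,V(X)$ with respect to the real variable $X_{ii}$ is $V'(X)_{ii}$. Integration by parts in that variable gives
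$$
0=\mathbf E\big[z_i+(UZ'U^*)_{ii}-X_{ii}-(f_\mu'/f_\mu)(X)_{ii}\big].
$$
Therefore
$$
\partial_{z_i}\log\Gamma=\mathbf E\big[(UZ'U^*)_{ii}-(f_\mu'/f_\mu)(X)_{ii}\big].
$$
Both matrices have operator norm at most $L$, the second by (5). This proves the bound for $z_i$. The bound for $z_i'$ follows by symmetry. ∎

*Proof of Lemma 3.* By Lemma 2, moving one node within $[-L,L]$ changes $\Gamma$ by a factor of at most $e^{4L^2}$. The Schur complement formula gives
$$
\langle b_x,b_{x'}\rangle_\mu=\frac{\Gamma((z,x),(z,x'))}{\Gamma(z,z)} .
$$
Moving both $x$ and $x'$ to a point where $\beta$ is attained proves (a).

The product of the cosines of the principal angles between $\mathcal V_z$ and $\mathcal V_{z'}$ equals $\Gamma(z,z')/\sqrt{\Gamma(z,z)\Gamma(z',z')}$. Moving $N$ nodes shows that this is at least $e^{-4L^2N}$. Each cosine is at most one, so the smallest satisfies the same bound. This proves (b). ∎

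## 7 Proofs in Section 3

*Proof of Lemma 4.* (a) By (5) and (C1), $|\ell_n|\le C$, and $|D_\mu(\theta)|\le C$ for complex $|\theta|\le L+1$. Cauchy's estimate bounds the derivatives. For $\theta\in[-L,L]$ and $|y|\le2$ we have $e_\theta(y)/f_\mu(y)\ge c$, so $D_\mu\ge c$.

The derivative $T_\mu'(\theta)$ is the variance of $Y$ under the empirical law reweighted by $e_\theta/(f_\mu D_\mu(\theta))$. This law gives mass at least $c$ to each of $[1,2]$ and $[-2,-1]$. Hence $T_\mu'\ge c$.

(b) The likelihood increases at least as much as the expected complete-data log-likelihood. With $T_j=T_\mu(\theta_j)$, the latter increase is
$$
\sum_jw_j^+\log\frac{w_j^+}{w_j}+\frac12\sum_jw_j^+\big[(T_j-\theta_j)^2-(T_j-\theta_j^+)^2\big].
$$
Apply Pinsker's inequality to the first sum. Since $\theta_j^+$ is the projection of $T_j$ onto an interval containing $\theta_j$, each bracket is at least $(\theta_j^+-\theta_j)^2$.

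(c) By (a), $T_{j+1}-T_j\ge c(\theta_{j+1}-\theta_j)$. Both endpoints of $I_{j+1}$ exceed those of $I_j$ by at least $\alpha$. The clipped value is the median of the point and the two endpoints. The median is monotone in each argument and commutes with translations, which gives the claim. ∎

*Proof of Lemma 5.* Write $a\lessapprox b$ for $a\le C^mb$, and recall that $C^m=\delta^{-o(1)}$. Abbreviate $\chi=\chi(\mu)$ and $\|\cdot\|=\|\cdot\|_\mu$, and put $\xi=2\delta+\sqrt\delta\,\chi$. Since $\chi>C_1\delta$, the choice of $C_1$ and $\delta_0$ ensures that
$$
\delta+\xi\le\tfrac14e^{-8L^2}\chi. \tag{13}
$$

*Step 1: choice of nodes.* For $S\subset\{1,\dots,k\}$ let
$$
\Phi(S)=\prod_{j\in S}w_j\prod_{i<j,\ i,j\in S}(\theta_i-\theta_j)^2,\qquad \Phi_l=\max_{|S|=l}\Phi(S),
$$
with $\Phi_0=1$ and $\Phi_{k+1}=0$. Let $l$ be the smallest positive integer such that $\Phi_{l+1}\le\kappa\Phi_l$ or $l=m$. Then $l\le\min(k,m)$. Also $\Phi_l>\kappa\Phi_{l-1}$; for $l=1$ this holds because $\Phi_1\ge1/k$.

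Let $S$ attain $\Phi_l$. Call its means $c_1,\dots,c_l$ the *nodes*, and put $q=\prod_a(x-c_a)$. Removing one index from $S$, or adding one, shows that
$$
w_jq'(\theta_j)^2>\kappa\quad(j\in S),\qquad\qquad w_jq(\theta_j)^2\le\kappa\quad(\text{all }j,\text{ if }l<m). \tag{14}
$$
In particular $|q'(c_a)|\ge\sqrt\kappa$, and $w_j\gtrapprox\kappa$ for $j\in S$.

*Step 2: the residual nearly vanishes at the nodes.* Let $c_a=\theta_j$ be a node. The step is slow, so Lemma 4(a,b) gives
$$
|r(c_a)|+|\theta_j^+-c_a|\le C\gamma/w_j\lessapprox\gamma/\kappa .
$$
If $c_a\in[-R,R]$, then $\theta_j^+$ is not an endpoint of $I_j$. So $\theta_j^+=T_\mu(c_a)$, and (1) gives $|r'(c_a)|\lessapprox\gamma/\kappa$.

If $c_a>R$, then $\theta_j^+$ is not the left endpoint of $I_j$, so $T_\mu(c_a)\ge\theta_j^+$. The case $c_a<-R$ is symmetric. Thus
$$
r'(c_a)\ge-\rho\quad\text{if }c_a>R,\qquad\qquad r'(c_a)\le\rho\quad\text{if }c_a<-R. \tag{15}
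$$

Let $z$ list $c_a$ with multiplicity $n_a=2$ if $c_a\in[-R,R]$, and with multiplicity $n_a=1$ otherwise. Its length $N$ satisfies $l\le N\le2l$. Put $Q=Q_z$ and $Q_a=Q/(x-c_a)^{n_a}$. Then
$$
|Q_a(c_a)|\ge(2L)^{-m}q'(c_a)^2\gtrapprox\kappa. \tag{16}
$$
The Hermite interpolant of $r$ at $z$ is
$$
h(x)=\sum_a\frac{Q_a(x)}{Q_a(c_a)}\Big\{r(c_a)+(n_a-1)(x-c_a)\Big[r'(c_a)-r(c_a)\frac{Q_a'(c_a)}{Q_a(c_a)}\Big]\Big\}.
$$
Hence $|h|\lessapprox\gamma\kappa^{-3}=\Lambda^{-34}$ on the disk $|x|\le L+1$. By Cauchy's estimate, $h$ satisfies the bounds in (10).

On the disk $|x|\le2L+\sqrt N$, the same formula gives $|h|\lessapprox m^m\Lambda^{-34}$. For $u\in\mathcal V_z$ we have $\mathcal R(u)=\lambda_u(r)=\lambda_u(h)$. So Lemma 1(a,c) yields
$$
|\mathcal R(u)|\le\delta^{30}\|u\|\qquad(u\in\mathcal V_z). \tag{17}
$$
Together with (7) and (C2), this gives
$$
\|\Pi_zF\|\le\xi. \tag{18}
$$

Suppose that $l=m$. Then $N\ge m$, and (8) and Lemma 1(d) give
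$$
\|(I-\Pi_z)F\|\le2(2L)^N(C/N)^{N/2}\le\delta^{3/2-o(1)}\le\delta .
$$
So $\chi\le\xi+\delta$, contradicting (13). Therefore $l<m$.

*Step 3: the remainder has a definite sign.* All zeros of $Q$ in $[-R,R]$ are double. Choose $\sigma\in\{\pm1\}$ with $\sigma Q\ge0$ on $[-R,R]$, and put $J=\int|Q|\,d\mu_*$.

By (14) and the Cauchy–Schwarz inequality,
$$
\int|Q|\,d\mu\lessapprox\sum_jw_j|q(\theta_j)|\le\sqrt{k\kappa}\le\delta^{3/2}.
$$
Lemma 1(d) gives $\beta\le C$. So (8) becomes
$$
\Big\|\sigma(I-\Pi_z)F-\int|Q(x)|\,b_x\,d\mu_*(x)\Big\|\le\delta. \tag{19}
$$
From (18) and (19) we get $\chi\le\xi+\delta+J\beta$. By (13),
$$
J\beta\ge\chi/2. \tag{20}
$$
Since $J\le(2L)^N$, this also shows that $\beta\gtrapprox\delta$.

Let $g(x)=r[z,x]$, so that $r=h+Qg$. For $x\in[-L,L]$,
$$
g(x)=\mathcal R(e[z,x])=\mathcal R(b_x)+\mathcal R(\Pi_ze[z,x]).
$$
The last term is at most $C\delta^{30}$ in absolute value, by (17) and Lemma 1(d). The function $b_x$ belongs to $\mathcal V_{(z,x)}$, so (C2) applies to it. Using (7), then (19) and Lemma 3(a), and finally (20) and (13), we obtain
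$$
\begin{aligned}
\sigma g(x)&\ge\sigma\langle b_x,(I-\Pi_z)F\rangle_\mu-\xi\beta-C\delta^{30}\\
&\ge\beta\big(e^{-8L^2}J\beta-\delta-\xi\big)-C\delta^{30}\\
&\ge\beta\delta-C\delta^{30}\ \ge\ \delta^3 .
\end{aligned} \tag{21}
$$

*Step 4: all nodes lie in $[-R,R]$.* Suppose that some node exceeds $R$, and let $c_a$ be the smallest such node. Then $\sigma Q\ge0$ on $[-R,c_a]$, and $c_a$ is a simple zero of $Q$. So $\sigma Q'(c_a)=-|Q_a(c_a)|$. By (16) and (21),
$$
r'(c_a)=h'(c_a)+Q'(c_a)g(c_a)\le\rho-C^{-m}\kappa\delta^3<-\rho .
$$
This contradicts (15). The same argument excludes nodes below $-R$. Hence $Q=q^2$, $\sigma=1$ and $N=2l$, and (10) is proved.

*Step 5: there is a spare component.* Suppose that $l=k$, so that $N=2k$ and $k<m$. By (20) and Lemma 1(d),
$$
\chi\le2J\beta\le2(2L)^{2k}(C/2k)^k\le(C_1/k)^k .
$$
This contradicts $\chi>\varepsilon$ for the first choice of $\varepsilon$.

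For the second choice, $\mu_*$ has at most $k$ atoms. Then $F\in\mathcal V_{z'}$ for a tuple $z'$ of length $2k$ containing the atoms of $\mu$ and $\mu_*$. Lemma 3(b) and (18) give
$$
\chi\le e^{8L^2k}\big(2\delta+\sqrt\delta\,\chi\big).
$$
Since $k<m$, we have $e^{8L^2k}\sqrt\delta\le1/2$. So $\chi\le4e^{8L^2k}\delta\le C_1^k\delta$, again a contradiction. Therefore $l<k$. ∎

*Proof of Lemma 6.* By Lemma 4(a), one step decreases $\sum_j\log w_j$ by at most $Ck\le\Lambda$. Gaps are at most $2L$, so by Lemma 4(c) one step decreases the sum of their logarithms by at most $CkK_0\le\Lambda$. This proves the first claim.

Now consider a slow step with $\chi(\mu)>\varepsilon$, and apply Lemma 5. By (10), $\log(w_j^+/w_j)=\log D_\mu(\theta_j)\ge-2\rho$ for every $j$. The total loss in $\Psi$ from the weights is thus at most $2Bk\rho\le2\Lambda^{-7}$.

*Case I: $|q(\theta_j)|\ge\Lambda^{-10}$ for some $j$.* By (10), $r(\theta_j)\ge\Lambda^{-23}-\rho$, so $\log(w_j^+/w_j)\ge\Lambda^{-23}/2$. Hence
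$$
\Psi^+-\Psi\ge\tfrac12\Lambda^2-2\Lambda^{-7}-\Lambda\ge1 .
$$

*Case II: $|q(\theta_j)|<\Lambda^{-10}$ for all $j$.* The partial fraction expansion
$$
\frac1{q(x)}=\sum_a\frac1{q'(c_a)(x-c_a)}
$$
and the bound $|q'(c_a)|\ge\sqrt\kappa$ show that every mean is within distance $\varsigma=m\Lambda^{-17/2}$ of a node. Distinct nodes are at least $(2L)^{-m}\Lambda^{-3/2}$ apart. So the intervals $U_a=[c_a-\varsigma,c_a+\varsigma]$ are disjoint, and they are separated by at least half that distance.

At each node, (10) gives $|r|,|r'|\le\rho$ and
$$
r''(c_a)=h''(c_a)+2q'(c_a)^2g(c_a)\ge2\Lambda^{-6}-\rho .
$$
By Lemma 4(a), throughout $U_a$ we have $|r|+|r'|\le C\varsigma$ and $r''\ge2\Lambda^{-6}-C\varsigma$. Therefore, on $U_a$,
$$
|T_\mu(x)-x|\le C\varsigma,\qquad T_\mu'=1+\frac{r''}{1+r}-\Big(\frac{r'}{1+r}\Big)^2\ge1+\Lambda^{-6}.
$$
In particular, no mean is clipped.

Every gap between consecutive means in the same $U_a$ is multiplied by at least $1+\Lambda^{-6}$. There is at least one such gap, because $l<k$. There are fewer than $m$ other gaps, and the logarithm of each changes by at most $C^m\varsigma\Lambda^{3/2}$. Their total change is at most $m^2C^m\Lambda^{-7}\le\Lambda^{-13/2}$. Hence
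$$
\Psi^+-\Psi\ge\tfrac12\Lambda^{-6}-\Lambda^{-13/2}-2\Lambda^{-7}\ge\Lambda^{-7}. \qquad∎
$$

## 8 Proofs in Section 4

*Proof of Lemma 7.* By Lemma 1(a) and the averaging formula for divided differences,
$$
S_n\le C_k\max_{0\le i\le2k}\ \sup_{|\theta|\le L,\ \nu\in\mathcal M_{L,2k}}\Big|(\mathbb E_n-\mathbb E)\frac{\partial_\theta^ie_\theta}{f_\nu}\Big| .
$$
These functions are indexed by $\theta$ and by the $2k$ weights and $2k$ atoms of $\nu$, which range over a bounded convex set. By (5), the functions and their gradients in these parameters are bounded by $C_ke^{C|y|}$. This envelope is square integrable, uniformly over $\mu_*$. The maximal inequality for Lipschitz parametric classes [vdV98, Example 19.7 and Corollary 19.35] gives $\mathbb ES_n\le C_k/\sqrt n$.

For (11), let $\nu_s=(1-s)\mu_*+s\mu\in\mathcal M_{L,2k}$, so that $f_{\nu_s}=f_{\mu_*}-sF$. Since $\int F\varphi=0$,
$$
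\ell_n(\mu_*)-\ell_n(\mu)=\int_0^1\mathbb E_n\frac F{f_{\nu_s}}\,ds,\qquad \mathbb E\frac F{f_{\nu_s}}=s\|F\|_{\nu_s}^2 .
$$
The function $F$ lies in a space $\mathcal V_z$ with $2k$ nodes. The definition of $S_n$ and Lemma 1(c) now give (11). ∎

*Proof of Lemma 8.* Let $\mathcal Y=[-3\sqrt{\log n},3\sqrt{\log n}]$. For large $n$ we have $P_{\mu_*}(\mathcal Y^c)\le n^{-4}$. So all observations lie in $\mathcal Y$ with probability at least $1-n^{-3}$, and we work on this event.

Consider pairs $(\mu,u)$ as in part (a), normalized by $\|u\|_\mu=1$. The number of nodes is $o(\log n)$. By Lemma 1(b,c) and the definition of $f_\mu$, the entire functions $u$ and $f_\mu$ are bounded by $n^{o(1)}$ on the disk $|y|\le6\sqrt{\log n}$. By (5), $f_\mu\ge n^{-o(1)}$ on $\mathcal Y$.

*A net.* The $j$th Taylor coefficients of $u$ and $f_\mu$ in the variable $y/(3\sqrt{\log n})$ are at most $n2^{-j}$. Truncate both series after $C\log n$ terms, and round the coefficients to multiples of $n^{-6}$. Choose one pair $(\mu,u)$ for each outcome that occurs. This gives a net of at most $e^{C\log^2n}$ pairs that approximates every $u$ and $f_\mu$ within $n^{-4}$ on $\mathcal Y$.

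Passing to the net changes $u/f_\mu$ and $\log f_\mu$ by at most $n^{-3}$ on $\mathcal Y$. It also changes
$$
\chi(\mu)^2=\int\frac{f_{\mu_*}^2}{f_\mu}\varphi-1\qquad\text{and}\qquad H^2(P_\mu,P_{\mu_*})=2-2\int\sqrt{f_\mu f_{\mu_*}}\,\varphi
$$
by at most $n^{-3}$, since $\int_{\mathcal Y^c}e^{C|y|}\varphi\le n^{-4}$.

*Part (a).* Let $\psi=(u/f_\mu)\mathbf 1_{\mathcal Y}$. By Lemma 1(b,c), $\mathbb E(u/f_\mu)^2\le n^{o(1)}$. So this truncation changes the expectation by at most $n^{-2+o(1)}$. We have $|\psi|\le n^{o(1)}$. Writing $f_{\mu_*}=f_\mu+F$ gives
$$
\mathbb E\psi^2\le\|u\|_\mu^2+\|\psi\|_\infty\|u\|_\mu\|F\|_\mu\le1+n^{o(1)}\chi(\mu).
$$
Apply Bernstein's inequality and a union bound. With probability at least $1-1/n$, every pair in the net satisfies
$$
|(\mathbb E_n-\mathbb E)\psi|\le C\log n\sqrt{\frac{1+n^{o(1)}\chi(\mu)}n}+n^{-1+o(1)}\le\frac{C\log n}{\sqrt n}+n^{-1/4}\chi(\mu).
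$$
The last step is the arithmetic–geometric mean inequality. The approximation bounds above extend this estimate to all pairs.

*Part (b).* For fixed $\mu$, put $\mathcal L=\ell_n(\mu_*)-\ell_n(\mu)$. Then
$$
\mathbb Ee^{n\mathcal L}=(1+\chi(\mu)^2)^n\le e^{n\chi(\mu)^2},\qquad \mathbb Ee^{-n\mathcal L/2}=(1-H^2/2)^n\le e^{-nH^2/2}.
$$
By Markov's inequality, $H^2-2x/n\le\mathcal L\le\chi(\mu)^2+x/n$ with probability at least $1-2e^{-x}$. Take $x=C\log^2n$, apply a union bound over the net, and use the approximation bounds once more. ∎
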